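\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\dif}{\,\mathrm d}

\title[The logarithmic Choquard equation]{The logarithmic Choquard equation:
uniqueness and nondegeneracy of groundstates and excited states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $a>0$ and $p\ge2$ the equation
\[
-\Delta u+au=\frac1{2\pi}\Bigl[\ln\frac1{|x|}*|u|^p\Bigr]|u|^{p-2}u
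\qquad\text{in }\R^2
\]
has exactly one positive solution up to translations, and that this solution
is \emph{nondegenerate}. For $p=2$ we also classify the radial solutions: up to
sign, there is exactly one with any given number of nodes, and it is
nondegenerate among radial functions. This classification also holds for the
three-dimensional Schr\"odinger--Newton equation. The nondegeneracy of the
positive planar solution for $p=2$ is due to D.~Bonheure, S.~Cingolani and
J.~Van Schaftingen (J. Funct. Anal., 2017).
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the Choquard equation
\begin{equation}\label{eqC}
-\Delta u+au=\bigl[\Phi_N*|u|^p\bigr]\,|u|^{p-2}u\qquad\text{in }\R^N,
\end{equation}
where $a>0$, $p\ge2$, $N\in\{2,3\}$ and
\[
\Phi_2(x)=\frac1{2\pi}\ln\frac1{|x|},\qquad \Phi_3(x)=\frac1{4\pi|x|}.
\]
Solutions are real and are sought in $X=H^1(\R^3)$ if $N=3$, and in
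\[
X=\Bigl\{u\in H^1(\R^2):\int_{\R^2}\ln(1+|x|)\,|u|^p<\infty\Bigr\}
\]
if $N=2$. To a solution $u$ we associate the potential $w=\Phi_N*|u|^p$ and the
linearized operator
\[
\cL\varphi=-\Delta\varphi+a\varphi-(p-1)w|u|^{p-2}\varphi
-p|u|^{p-2}u\,\bigl[\Phi_N*(|u|^{p-2}u\varphi)\bigr].
\]

For $N=3$ and $p=2$, equation \eqref{eqC} models Pekar's polaron and a
\emph{self-gravitating quantum particle} \cite{MPT}. E.\,H.~Lieb proved that its
groundstate exists and is unique \cite{Lieb}. Nondegeneracy was obtained by
E.~Lenzmann \cite{Lenzmann} and by J.~Wei and M.~Winter \cite{WW}.

In the plane the kernel \emph{changes sign and is unbounded at infinity}. For
$p=2$, J.~Stubbe introduced the space $X$ \cite{Stubbe}; Ph.~Choquard, J.~Stubbe
and M.~Vuffray proved the uniqueness of the positive radial solution
\cite{CSV}; and S.~Cingolani and T.~Weth showed that every positive solution is
radial up to translation \cite{CW}. D.~Bonheure, S.~Cingolani and
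J.~Van Schaftingen then determined the kernel of $\cL$.

\begin{theorem}[\cite{BCV}]\label{thmBCV}
If $N=p=2$ and $u\in X$ is a positive solution of \eqref{eqC}, then
$\ker\cL=\operatorname{span}\{\partial_1u,\partial_2u\}$.
\end{theorem}

For $N=2$ and $p\ge2$, D.~Cao, W.~Dai and Y.~Zhang proved existence results and
showed that \emph{every positive solution $u\in X$ of \eqref{eqC} is radially
symmetric about some point} \cite[Corollary 1.8]{CDZ}. For the Riesz kernels
$|x|^{\alpha-N}$ with $0<\alpha<N$, uniqueness and nondegeneracy of positive
solutions have just been established by S.~Fan, G.-D.~Li and J.~Zhang for all
subcritical $p\ge2$ \cite{FLZ}, and by J.~Xia, C.~Zhang and X.~Zhang in a range
of parameters with $N\ge3$ and $\alpha\ge2$ \cite{XZZ}. These theorems do not
cover the logarithmic kernel. Their proofs work with the measure $wu^p\dif x$,
which is no longer positive in our setting. Our first result settles the
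logarithmic case.

\begin{theorem}\label{thmPos}
Let $N=2$, $a>0$ and $p\ge2$. Up to translations, \eqref{eqC} has exactly one
positive solution $u\in X$. The operator $\cL$ has exactly one negative
eigenvalue, counted with multiplicity, and
\[
\ker\cL=\operatorname{span}\{\partial_1u,\partial_2u\}.
\]
\end{theorem}

The range $p\ge2$ cannot be enlarged (Remark~\ref{remSub}).

We next drop the assumption of positivity. For $p=2$, radial solutions with any
number of nodes, the \emph{excited states}, were found numerically in $\R^3$ by
I.~Moroz, R.~Penrose and P.~Tod \cite{MPT}. Their existence was proved by P.~Tod
and I.~Moroz in $\R^3$ \cite{TM}, and by J.~Stubbe and M.~Vuffray in $\R^2$
\cite{SV}. For the local equation $-\Delta u+u=|u|^{p-2}u$ in dimension
$N\ge3$, uniqueness of excited states is a recent theorem of M.~Tang
\cite{Tang}. For \eqref{eqC} we know of no published proof in either dimension.
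The question is the subject of R.~Hingtgen's dissertation \cite{Hingtgen}, whose
results we have not been able to compare with ours, and it is left open for a
trapped version of the equation in \cite{Ficek}. Our main result is the
following.

\begin{theorem}\label{thmNodal}
Let $N\in\{2,3\}$, $a>0$ and $p=2$. For every integer $k\ge0$, \eqref{eqC} has
exactly one radial solution $u\in X$ such that $u(0)>0$ and $u$ has exactly $k$
zeros in $(0,\infty)$. On radial functions, $\cL$ has trivial kernel and exactly
$k+1$ negative eigenvalues, counted with multiplicity. If $N=2$, the kernel of
$\cL$ in the whole of $L^2(\R^2)$ satisfies
\[
2\le\dim\ker\cL\le2k+2 .
\]
\end{theorem}

A nontrivial radial solution has finitely many zeros, so Theorem~\ref{thmNodal}
lists all of them up to sign. Theorem~\ref{thmBCV} is the case $p=2$ of
Theorem~\ref{thmPos}, and also the case $N=2$, $k=0$ of Theorem~\ref{thmNodal}.
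We do not decide whether $\dim\ker\cL=2$ when $k\ge1$, and we do not treat
sign-changing solutions for $p>2$.

In \cite{Lenzmann,BCV} the radial kernel is studied through a Volterra equation,
using both $p=2$ and $u>0$. We argue differently. A radial perturbation which
preserves, to first order, the mass of $|u|^p$ \emph{on each nodal domain} comes
from a radial \emph{displacement} of this density. In terms of the displacement,
the quadratic form of $\cL$ is local and of fourth order, and we prove that it
is positive. Displacement variables are classical in the theory of stellar
oscillations \cite{Chandra} and underlie R.~McCann's displacement convexity
\cite{McCann}. The point here is that they remain regular across the nodes, so
that each nodal domain costs only one linear constraint.

Section~\ref{secFrame} collects the properties of radial solutions and of $\cL$
that we need, and Section~\ref{secDisp} contains the identity behind the change
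of unknown. Theorem~\ref{thmPos} is proved in Section~\ref{secPos}. The spectral
assertions of Theorem~\ref{thmNodal} are proved in Section~\ref{secNodal}, and
existence and uniqueness are deduced from them in Section~\ref{secShoot}.

\section{Variational framework}\label{secFrame}

\subsection{Radial solutions}
Let $u\in X$ be a nontrivial radial solution of \eqref{eqC}, and assume either
that $N=2$ and $u>0$, or that $p=2$. By elliptic regularity $u$ and $w$ are
smooth, hence they are smooth functions of $r^2=|x|^2$. A prime denotes
$\mathrm d/\mathrm dr$, and a dot denotes $\mathrm d/\mathrm dt$, where
\[
t=\ln r .
\]
We set $m(r)=\int_0^r|u|^ps^{N-1}\dif s$ and $M=m(\infty)$. By Newton's theorem,
$w'=-r^{1-N}m$, and as $r\to\infty$ we have $w=-M\ln r+o(1)$ if $N=2$ and
$w=o(1)$ if $N=3$. The letters $c,C$ denote positive constants.

\begin{lemma}\label{lemDecay}
Let $u\not\equiv0$ be a bounded solution of $u''+\frac{N-1}ru'+Vu=0$ on
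$[1,\infty)$, where $V$ is continuous and $\limsup_{r\to\infty}V<0$. Then
$u\ne0$ and $-u'/u\ge c$ for large $r$. If moreover $V=O(\ln r)$, then
$-u'/u\le C\ln r$ for large $r$.
\end{lemma}

\begin{proof}
The function $U=r^{(N-1)/2}u$ satisfies $U''=WU$, with $W\ge c^2$ for large $r$.
If $UU'\ge0$ at a large radius, then $U$ grows exponentially, which is excluded.
Hence $\kappa=-U'/U$ is a positive solution of $\kappa'=\kappa^2-W$ on a
half-line. If $\kappa<c$ somewhere, then $\kappa$ reaches $0$, so $\kappa\ge c$.
Under the last assumption, $W\le(\ln r)^2$ for large $r$. If $\kappa>2\ln r$ at
a large radius, this inequality persists, $\kappa'\ge\frac34\kappa^2$, and
$\kappa$ blows up. So $\kappa\le2\ln r$.
\end{proof}

We apply this with $V=w|u|^{p-2}-a$. It follows that $u$, $u'$ and $u''$ decay
exponentially and that $u$ has finitely many zeros, all of them simple.

\subsection{The linearized operator}
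By the decay of $u$, the nonlocal term of $\cL$ is a Hilbert--Schmidt operator
on $L^2(\R^N)$. Thus $\cL$ is self-adjoint, its essential spectrum lies in
$[a,\infty)$, and its form domain $\cH$ is $X$ if $N=p=2$ and $H^1(\R^N)$
otherwise.

Let $Q$ be the quadratic form of $\cL$ on radial functions, divided by the area
of the unit sphere. For a radial $\varphi\in\cH$, let
\[
\mu_\varphi(r)=\int_0^r|u|^{p-2}u\,\varphi\,s^{N-1}\dif s .
\]
If $\mu_\varphi(\infty)=0$, Newton's theorem and an integration by parts give
\begin{equation}\label{eqQ}
Q(\varphi)=\int_0^\infty\Bigl(\varphi'^2+\bigl(a-(p-1)w|u|^{p-2}\bigr)\varphi^2\Bigr)
r^{N-1}\dif r-p\int_0^\infty\mu_\varphi^2\,r^{1-N}\dif r .
\end{equation}

When $N=2$ we split $\cL$ into angular modes, as in \cite{BCV}. On the functions
$\varphi(r)\cos\ell\vartheta$ and $\varphi(r)\sin\ell\vartheta$, with
$\ell\ge1$, its form is $\pi Q_\ell(\varphi)$, where
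\begin{multline}\label{eqQl}
Q_\ell(\varphi)=\int_\R\Bigl(\dot\varphi^2+\bigl(\ell^2+ar^2
-(p-1)r^2w|u|^{p-2}\bigr)\varphi^2\Bigr)\dif t\\
-p\int_\R j_\varphi\,(\ell^2-\partial_t^2)^{-1}j_\varphi\dif t,
\qquad j_\varphi=r^2|u|^{p-2}u\varphi .
\end{multline}
These forms have a common domain, and Plancherel's identity shows that
\begin{equation}\label{eqMono}
Q_{\ell+1}(\varphi)>Q_\ell(\varphi)\qquad\text{if }\varphi\ne0,\ \ell\ge1 .
\end{equation}
By translation invariance, $u'$ belongs to the kernel of $Q_1$.

The \emph{index} of a form is the largest dimension of a subspace on which it is
negative definite. We shall compute indices as follows.

\begin{lemma}\label{lemCount}
Suppose that a quadratic form is positive definite on a subspace of codimension
at most $n$, and negative definite on a subspace $Y$ of dimension $n$. Then it
has index $n$ and trivial kernel, and it is positive definite on the subspace
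orthogonal to $Y$ with respect to the form.
\end{lemma}

\begin{proof}
If one of the conclusions failed, the form would be nonpositive on a subspace of
dimension $n+1$. Such a subspace meets the positive one nontrivially.
\end{proof}

\begin{remark}\label{remDense}
The space $C_c^\infty(0,\infty)$ is dense in the domain of $Q_\ell$. Since
points have zero capacity, it is also dense in the radial functions of $\cH$,
and $C_c^\infty(0,R)$ is dense in the radial functions of $H_0^1(B_R)$. A dense
subspace intersects a closed subspace of finite codimension in a dense subset of
the latter. The approximation can therefore be made so as to preserve finitely
many continuous linear constraints.
\end{remark}

\section{Radial displacements}\label{secDisp}

Our perturbations will have the form $f\dot\eta+g\eta$, where $\eta$ measures a
displacement. All the computations of second variations rest on one identity.

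\begin{lemma}\label{lemId}
Let $f,g,W$ be smooth functions of $t$ on an open interval, and let
\[
\cA=-\partial_t^2+W,\qquad \cD\eta=f\dot\eta+g\eta,\qquad
\cD^*\psi=g\psi-\partial_t(f\psi).
\]
Set
\[
K_1=f\cA f+g^2+\dot fg-3f\dot g,\qquad K_0=\cD^*\cA g .
\]
Then, for every smooth $\eta$,
\begin{equation}\label{eqOp}
\cD^*\cA\cD\eta=\partial_t^2(f^2\ddot\eta)-\partial_t(K_1\dot\eta)+K_0\eta .
\end{equation}
If $\eta$ has compact support and $\phi=\cD\eta$, then
\begin{equation}\label{eqForm}
\int\bigl(\dot\phi^2+W\phi^2\bigr)\dif t
=\int\bigl(f^2\ddot\eta^2+K_1\dot\eta^2+K_0\eta^2\bigr)\dif t .
\end{equation}
\end{lemma}

\begin{proof}
We expand $\dot\phi^2+W\phi^2$, where
$\dot\phi=f\ddot\eta+(\dot f+g)\dot\eta+\dot g\eta$, and integrate the mixed
terms by parts, using
\[
2\dot\eta\ddot\eta=\partial_t(\dot\eta^2),\qquad
\eta\ddot\eta=\partial_t(\eta\dot\eta)-\dot\eta^2,\qquad
2\eta\dot\eta=\partial_t(\eta^2).
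\]
This gives \eqref{eqForm} with some coefficient $K_0$, and with
\[
K_1=(\dot f+g)^2-\partial_t\bigl(f(\dot f+g)\bigr)-2f\dot g+Wf^2,
\]
which is the stated expression. Two formally symmetric differential operators
with the same quadratic form coincide, so \eqref{eqOp} holds. Taking $\eta=1$
identifies $K_0$.
\end{proof}

\section{Nondegeneracy and uniqueness of the positive solutions}\label{secPos}

In this section $N=2$. By the symmetry result of \cite{CDZ} quoted above, it
suffices to consider a positive radial solution $u$. We set
\[
q=\frac1p,\qquad \theta=1-2q\ge0,\qquad \sigma=r^2u^p,\qquad
F=r^2wu^{p-2},\qquad y=-\frac{\dot u}u ,
\]
so that
\begin{equation}\label{eqT}
\ddot u=(ar^2-F)u,\qquad \dot w=-m,\qquad \dot m=\sigma,\qquad
\dot\sigma=(2-py)\sigma .
\end{equation}

\subsection{Radial eigenfunctions}
We first show that $\ln m$ is a strictly concave function of $t$.

\begin{lemma}\label{lemConc}
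We have $y>0$, and the function $\eta_*=m/\sigma$ satisfies $\dot\eta_*>0$.
\end{lemma}

\begin{proof}
The function $E=u'^2-au^2+2qwu^p$ vanishes at infinity and satisfies
$E'=-2u'^2/r+2qw'u^p<0$. Hence $E>0$. At any point where $u'=0$, including the
origin, we thus have $wu^{p-2}>a$ and $u''<0$. Therefore $u'<0$ on $(0,\infty)$,
that is, $y>0$.

We claim that $\dot y>0$ wherever $y\le2q$. By \eqref{eqT},
\begin{gather*}
\dot y=y^2+F-ar^2=\frac{r^2E}{u^2}+\theta F,\\
\ddot y=2y\dot y+\bigl(2-(p-2)y\bigr)F-r^2mu^{p-2}-2ar^2 .
\end{gather*}
Suppose that $y\le2q$ and $\dot y\le0$ at some $t_1$. The first line gives
$F(t_1)<0$, and so $F<0$ on $[t_1,\infty)$, because $w$ decreases. By the second
line, $\ddot y<0$ as long as $y\le2q$ and $\dot y\le0$. Hence $y$ decreases on
$[t_1,\infty)$. This is impossible, since $y\to\infty$ by Lemma~\ref{lemDecay}.

Now $\dot\eta_*=1-(2-py)m/\sigma$, which is positive if $y(t)\ge2q$. If
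$y(t)<2q$, the claim shows that $y<y(t)$ on $(-\infty,t)$, and then
\[
\bigl(2-py(t)\bigr)m(t)<\int_{-\infty}^t(2-py)\sigma=\sigma(t).\qedhere
\]
\end{proof}

\begin{proposition}\label{propPos}
If $\varphi\in\cH\setminus\{0\}$ is radial and $\mu_\varphi(\infty)=0$, then
$Q(\varphi)>0$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lemId} with $f=qu$, $g=\dot u+2qu$ and $W=ar^2-(p-1)F$.
For all smooth $\eta$ and $\Psi$,
\begin{equation}\label{eqDD}
r^2u^{p-1}\cD\eta=q\,\partial_t(\sigma\eta),\qquad
\cD^*(r^2u^{p-1}\Psi)=-q\sigma\dot\Psi .
\end{equation}
The equation for $u$ in \eqref{eqT} and its derivative give
\[
\cA u=-(p-2)r^2u^{p-1}w,\qquad
\cA\dot u=r^2u^{p-1}\bigl(2w-m-2au^{2-p}\bigr).
\]
Hence $\cA g=r^2u^{p-1}(4qw-m-2au^{2-p})$, and
\[
K_0=q\sigma^2+\Gamma,\qquad\text{where}\quad
\Gamma=4q^2m\sigma+2\theta ar^2u^2y>0 .
\]

Let $\cT\chi=-\partial_t(f^2\dot\chi)+K_1\chi$. We show that
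$\chi_*=\dot\eta_*$, which is positive by Lemma~\ref{lemConc}, is a
supersolution of $\cT$. By \eqref{eqDD} we have $\cD\eta_*=qu$, and so
$\cD^*\cA\cD\eta_*=-q\theta\sigma m$. Thus \eqref{eqOp} reads
\[
\partial_t(\cT\chi_*)=K_0\eta_*+q\theta\sigma m>0 .
\]
As $t\to-\infty$, the functions $f$, $\dot f$ and $K_1$ stay bounded. The
$t$-derivatives of $\eta_*$ tend to $0$, since $\eta_*$ is a smooth function of
$r^2$. Hence $\cT\chi_*\to0$, and therefore $\cT\chi_*>0$ on $\R$. For
$\chi\in C_c^\infty(\R)$ we obtain
\[
\int_\R\bigl(f^2\dot\chi^2+K_1\chi^2\bigr)\dif t
=\int_\R\Bigl(f^2\chi_*^2\Bigl|\partial_t\frac\chi{\chi_*}\Bigr|^2
+\frac{\cT\chi_*}{\chi_*}\chi^2\Bigr)\dif t\ge0 .
\]

Let now $\varphi\in C_c^\infty(0,\infty)$ satisfy $\mu_\varphi(\infty)=0$. Then
$\eta=\mu_\varphi/(q\sigma)$ belongs to $C_c^\infty(\R)$, and $\varphi=\cD\eta$
by \eqref{eqDD}. The last term of \eqref{eqQ} equals
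$-q\int\sigma^2\eta^2\dif t$. By \eqref{eqForm} and the preceding inequality with
$\chi=\dot\eta$,
\[
Q(\varphi)\ge\int_\R\Gamma\,\Bigl(\frac{\mu_\varphi}{q\sigma}\Bigr)^2\dif t .
\]
By Remark~\ref{remDense} and Fatou's lemma, this holds for every radial
$\varphi\in\cH$ with $\mu_\varphi(\infty)=0$. The right-hand side is positive
unless $\varphi=0$.
\end{proof}

Since $\cL u=-(2p-2)(-\Delta u+au)$, we have $Q(u)<0$. By Lemma~\ref{lemCount},
$Q$ has index one and trivial kernel, and
\begin{equation}\label{eqTangent}
Q(\varphi)>0\quad\text{if $\varphi\ne0$ is radial and }
\int_{\R^2}(\nabla u\cdot\nabla\varphi+au\varphi)=0 .
\end{equation}

\subsection{Nonradial eigenfunctions}
Here we use the nonlocal groundstate representation of \cite{MVS}, as suggested
in the last remark of \cite{BCV}. The operator $(1-\partial_t^2)^{-1}$ has kernel
$\frac12e^{-|t-s|}$, and $u'$ is a negative element of the kernel of $Q_1$. For
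$\zeta\in C_c^\infty(\R)$ it follows that
\[
Q_1(u'\zeta)=\int_\R u'^2\dot\zeta^2\dif t
+\frac p4\iint_{\R^2}e^{-|t-s|}j_{u'}(t)\,j_{u'}(s)
\bigl(\zeta(t)-\zeta(s)\bigr)^2\dif t\dif s ,
\]
where $j_{u'}<0$. By density and Fatou's lemma, $Q_1(\varphi)$ is bounded from
below by the double integral term, with $\zeta=\varphi/u'$, for every $\varphi$
in its domain. Thus $Q_1\ge0$, with equality only on the multiples of $u'$. By
\eqref{eqMono}, $Q_\ell$ is positive definite for $\ell\ge2$. This proves the
assertions on $\cL$ in Theorem~\ref{thmPos}.

\subsection{Existence and uniqueness}
We now show that two solutions of index one cannot coexist. The argument is a
gradient flow version of the two-well argument in \cite{XZZ}.

\begin{proof}[End of the proof of Theorem~\ref{thmPos}]
For $p=2$, existence and uniqueness are known \cite{CSV,CW}, and they are proved
again in Section~\ref{secShoot}. Let $p>2$. Let $H$ be the space of radial
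functions in $H^1(\R^2)$, with $\|v\|^2=\int|\nabla v|^2+av^2$. By Rellich's
theorem and Strauss's inequality $|v(r)|\le Cr^{-1/2}\|v\|$, the space $H$ embeds
compactly in $L^p\bigl((1+|\ln|x||)\dif x\bigr)$. In particular $H\subset X$.
On radial functions, the kernel $\ln|x-x'|$ may be replaced by
$\ln\max(|x|,|x'|)$. Therefore
\[
J(v)=\int_{\R^2}(\Phi_2*v_+^p)\,v_+^p
\]
is of class $C^2$ on $H$. Its gradient is Lipschitz continuous on bounded sets,
and maps weakly convergent sequences to strongly convergent ones.

Let $\Sigma=\{v\in H:\|v\|=1,\ J(v)>0\}$. The critical points of $J$ on $\Sigma$
are the solutions of $\nabla J(v)=2pJ(v)v$. They are positive, as we see by
testing with $v_-$ and applying the strong maximum principle. The map
$v\mapsto u=J(v)^{-1/(2p-2)}v$ is a bijection from these critical points onto
the positive radial solutions of \eqref{eqC}. At such a point, the Hessian of
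$J|_\Sigma$ in a tangent direction $\varphi$ is
\[
J''(v)[\varphi,\varphi]-2pJ(v)\|\varphi\|^2=-4\pi p\,J(v)\,Q(\varphi).
\]
The form $2\pi Q$ is a compact perturbation of $\|\cdot\|^2$, so $Q$ is coercive
on the tangent space by \eqref{eqTangent}. Every critical point is thus an
asymptotically stable equilibrium of the gradient flow
\[
\frac{\mathrm dv}{\mathrm d\tau}=\nabla J(v)-2pJ(v)v\qquad\text{on }\Sigma .
\]

This flow exists for all $\tau\ge0$, and $J$ is nondecreasing and bounded along
it. Each trajectory therefore contains a sequence $(v_n)$, taken at times tending
to infinity, such that $\nabla J(v_n)-2pJ(v_n)v_n\to0$ and $\lim J(v_n)>0$. By
the compactness of $\nabla J$, a subsequence converges to a critical point. By
stability, the whole trajectory converges to it. Hence the basins of attraction
of the critical points form a partition of $\Sigma$ into open sets.

Finally, for $\lambda>0$,
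\[
J\bigl(v(\lambda\,\cdot)\bigr)=\lambda^{-4}\Bigl(J(v)
+\frac{\ln\lambda}{2\pi}\Bigl(\int_{\R^2}v_+^p\Bigr)^2\Bigr).
\]
Thus $\Sigma\ne\emptyset$, and a critical point exists. Let $v_0,v_1$ be critical
points and let $v_s=(1-s)v_0+sv_1$. Then $J(v_s(\lambda\,\cdot))>0$ if
$s\in\{0,1\}$ and $\lambda\ge1$, and also for all $s\in[0,1]$ if $\lambda$ is
large. After normalization, this gives a path from $v_0$ to $v_1$ in $\Sigma$.
A path cannot leave a basin, so $v_0=v_1$.
\end{proof}

\begin{remark}\label{remSub}
If $N=2$ and $1<p<2$, no positive classical solution $u\in X$ vanishes at
infinity. Indeed $w\to-\infty$, so that $\Delta u\ge u^{p-1}$ outside a ball. For
small $c>0$, the function $\bar u=c(R-|x|)_+^{2/(2-p)}$ satisfies
$\Delta\bar u\le\bar u^{p-1}$ away from the origin. If $R$ is large, the
comparison principle gives $u\le\bar u$ outside that ball, and $u$ has compact
support.
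\end{remark}

\section{Nondegeneracy of the excited states}\label{secNodal}

From now on $p=2$ and $N\in\{2,3\}$. We consider smooth radial solutions, with
$u(0)>0$, of the system
\begin{equation}\label{eqS}
\Delta u+Vu=0,\qquad -\Delta V=u^2,
\end{equation}
and of its linearization
\begin{equation}\label{eqLS}
\Delta\varphi+V\varphi+u\psi=0,\qquad -\Delta\psi=2u\varphi .
\end{equation}
Here $V'=-r^{1-N}m<0$. The system \eqref{eqS} is invariant under the scaling
$(u,V)\mapsto\lambda^2(u,V)(\lambda\,\cdot)$. Hence \eqref{eqLS} has the solution
\[
(\Lambda u,\Lambda V)=(2u+ru',\,2V+rV').
\]

We call a global solution of \eqref{eqS} a \emph{bound state} if $u$ is bounded
and $\lim_{r\to\infty}V\in[-\infty,0)$. By the first part of
Lemma~\ref{lemDecay}, $u$ then decays exponentially. So $V-\Phi_N*u^2$ is
constant, $V=O(\ln r)$, and the second part of the lemma applies too. If $u$ is a
radial solution of \eqref{eqC} with $u(0)>0$, then $(u,w-a)$ is a bound state.

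\subsection{Radial eigenfunctions}
We treat two cases together.
\begin{itemize}
\item[(i)] $R=\infty$ and $(u,V)$ is a bound state.
\item[(ii)] $R<\infty$, $(u,V)$ solves \eqref{eqS} on $\overline{B_R}$, and
$u(R)=0$.
\end{itemize}
Let $z_1<\dots<z_k$ be the zeros of $u$ in $(0,R)$. Let $\cH_0$ be the space of
radial functions $\varphi$ with $\mu_\varphi(R)=0$ which belong to $\cH$ in
case~(i), and to $H_0^1(B_R)$ in case~(ii). In accordance with \eqref{eqQ}, we
set on $\cH_0$
\[
Q(\varphi)=\int_0^R(\varphi'^2-V\varphi^2)\,r^{N-1}\dif r
-2\int_0^R\mu_\varphi^2\,r^{1-N}\dif r .
\]

\begin{proposition}\label{propNodal}
On $\cH_0$, the form $Q$ has index $k$ and trivial kernel.
\end{proposition}

\begin{proof}
The functions of $\cH_0$ which are a constant multiple of $u$ on each nodal
interval form a space of dimension $k$. The first integral in $Q$ vanishes on
this space, so $Q$ is negative definite on it. By Lemma~\ref{lemCount}, it
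suffices to prove that $Q$ is positive definite on
\[
\cH_1=\{\varphi\in\cH_0:\mu_\varphi(z_1)=\dots=\mu_\varphi(z_k)=0\}.
\]

Let $\nu=(N-2)/2$, $v=r^\nu u$ and $W=\nu^2-r^2V$, so that $\ddot v=Wv$. We have
$-\dot W=r^2\Lambda V$ and, by \eqref{eqS},
\begin{equation}\label{eqLV}
\partial_t(\Lambda V)=2\dot V+\ddot V=-(4-N)r^{2-N}m-r^2u^2<0 .
\end{equation}
The function
\[
h=\dot v^2-v\ddot v=\dot v^2-Wv^2
\]
satisfies $\dot h=r^2v^2\Lambda V$. By \eqref{eqLV}, $\dot h$ can change sign
only from positive to negative. As $t\to-\infty$ we have $h\to0$. At the other
end, $h\to0$ in case~(i) and $h\to\dot v^2>0$ in case~(ii). Hence $h\ge0$.

We apply Lemma~\ref{lemId} with this $W$, with $f=v/2$ and with $g=\dot v+v$.
Then
\[
r^2v\,\cD\eta=\tfrac12\partial_t(r^2v^2\eta),\qquad
\cD^*(r^2v\Psi)=-\tfrac12r^2v^2\dot\Psi .
\]
Since $\cA f=0$ and $\cA g=-\dot Wv=r^2v\Lambda V$, we obtain from \eqref{eqLV}
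\[
K_1=\tfrac32h+v\dot v+v^2,\qquad
K_0=\tfrac{4-N}2\,r^2mu^2+\tfrac12r^{N+2}u^4 .
\]

Let $\varphi\in\cH_1\cap C_c^\infty(0,R)$, and set
\[
\phi=r^\nu\varphi,\qquad \eta=\frac{2\mu_\varphi}{r^Nu^2}.
\]
At each $z_j$, both $\mu_\varphi$ and $\mu_\varphi'=r^{N-1}u\varphi$ vanish,
while $u^2$ has a zero of order exactly two. Hence $\eta$ is \emph{smooth across
the nodes}, and it has compact support. Since $\dot\mu_\varphi=r^2v\phi$, we have
$\phi=\cD\eta$. The first integral in $Q(\varphi)$ equals
$\int(\dot\phi^2+W\phi^2)\dif t$, and the second term equals
$-\frac12\int r^{N+2}u^4\eta^2\dif t$. Moreover, an integration by parts gives
\[
\int\Bigl(\tfrac14v^2\ddot\eta^2+(v\dot v+v^2)\dot\eta^2\Bigr)\dif t
=\int\tfrac14v^2(\ddot\eta-2\dot\eta)^2\dif t .
\]
Therefore \eqref{eqForm} yields
\begin{equation}\label{eqSOS}
Q(\varphi)=\int\Bigl(\tfrac14v^2(\ddot\eta-2\dot\eta)^2+\tfrac32h\dot\eta^2
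+\tfrac{4-N}2\,r^2mu^2\eta^2\Bigr)\dif t .
\end{equation}
By Remark~\ref{remDense} and Fatou's lemma, for every $\varphi\in\cH_1$,
\[
Q(\varphi)\ge2(4-N)\int_0^R\frac{m\,\mu_\varphi^2}{r^{2N-1}u^2}\dif r .
\]
The right-hand side is positive unless $\varphi=0$.
\end{proof}

\begin{corollary}\label{corLin}
If $(\varphi,\psi)$ is a smooth radial solution of \eqref{eqLS} in $B_R$ and
$\varphi\in\cH_0$, then $\varphi=\psi=0$.
\end{corollary}

\begin{proof}
We have $\psi'=-2r^{1-N}\mu_\varphi$. For
$\tilde\varphi\in\cH_0\cap C_c^\infty(0,R)$, an integration by parts gives
\[
\int_0^Ru\psi\tilde\varphi\,r^{N-1}\dif r
=2\int_0^R\mu_\varphi\,\mu_{\tilde\varphi}\,r^{1-N}\dif r .
\]
By the first equation in \eqref{eqLS} and by density, $\varphi$ lies in the
kernel of $Q$ on $\cH_0$. Hence $\varphi=0$, and then $u\psi=0$.
\end{proof}

\begin{corollary}\label{corRad}
If $u$ is a radial solution of \eqref{eqC} with $u(0)>0$ and $k$ zeros, then on
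radial functions $\cL$ has trivial kernel and exactly $k+1$ negative eigenvalues.
\end{corollary}

\begin{proof}
Let $V=w-a$. An integration by parts gives
\begin{equation}\label{eqMassL}
\mu_{\Lambda u}(\infty)=\tfrac{4-N}2M>0 .
\end{equation}
By \eqref{eqLS}, $\cL\Lambda u=u\bigl(\Lambda V-2\Phi_N*(u\Lambda u)\bigr)$. The
expression in parentheses is radial and harmonic, hence constant. Its limit at
infinity is $-(2a+M)$ if $N=2$, and $-2a$ if $N=3$. So $\cL\Lambda u$ is a
negative multiple of $u$. The radial functions of $\cH$ therefore split as
$\cH_0\oplus\R\Lambda u$, the sum is orthogonal for $Q$, and $Q(\Lambda u)<0$. We
conclude by Proposition~\ref{propNodal}.
\end{proof}

\subsection{Nonradial eigenfunctions}
Let $N=2$, let $u$ be as in Corollary~\ref{corRad}, and let $V=w-a$. As $u'$
changes sign when $k\ge1$, the groundstate representation is of no use, and we
turn again to displacements. On the domain of $Q_1$, the functionals
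$G_\varphi(r)=\int_0^ru\varphi\dif s$ are continuous for $0<r\le\infty$.

\begin{proposition}\label{propOne}
The form $Q_1$ is positive definite on the subspace defined by
$G_\varphi(z_1)=\dots=G_\varphi(z_k)=G_\varphi(\infty)=0$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lemId} with $W=1-r^2V$, $f=u/(2r)$ and $g=\dot u/r=u'$. Then
$\cD\zeta=(u^2\zeta)'/(2u)$, $\cA f=\dot u/r$ and $\cA g=r\dot Vu$. With
$h=\dot u^2-u\ddot u$ as before, we find
\[
K_1=\frac{3(h+u\dot u)}{2r^2},\qquad
K_0=\dot Vu\dot u-\tfrac12\partial_t(\dot Vu^2)=\tfrac12r^2u^4 .
\]
Let $\varphi\in C_c^\infty(0,\infty)$ satisfy the constraints. As before,
$\zeta=2G_\varphi/u^2$ is smooth with compact support, and $\varphi=\cD\zeta$.
Since $j_\varphi=(\partial_t-1)(rG_\varphi)$, the last term of \eqref{eqQl}
equals $-2\int r^2G_\varphi^2\dif t=-\int K_0\zeta^2\dif t$. Let
$\chi=\zeta'=\dot\zeta/r$, so that $\ddot\zeta/r=\dot\chi+\chi$. By
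\eqref{eqForm} and an integration by parts,
\[
Q_1(\varphi)=\int_\R\bigl(\tfrac14u^2\dot\chi^2+b\chi^2\bigr)\dif t,
\qquad b=\tfrac32h+u\dot u+\tfrac14u^2 .
\]

We show that $b>0$ by treating it as a Pohozhaev-type function, in the spirit of
\cite{SW}. Since $h=\dot u^2+r^2Vu^2$ and $\dot V<0$, we have
$\dot h\le2(h-\dot u^2)$. Also $\partial_t(u\dot u)=2\dot u^2-h$. Hence
\[
\dot b-\tfrac43b\le-\dot u^2-\tfrac56u\dot u-\tfrac13u^2<0,
\]
because $(\frac56)^2<\frac43$ and $(u,\dot u)\ne(0,0)$. Thus $e^{-4t/3}b$
decreases strictly to $0$, and $b>0$.

By Remark~\ref{remDense} and Fatou's lemma, $Q_1(\varphi)\ge\int b\chi^2\dif t$
for every $\varphi$ satisfying the constraints, where $\chi=(2G_\varphi/u^2)'$
off the nodes. If $Q_1(\varphi)\le0$, then $\zeta=2G_\varphi/u^2$ is constant on
each nodal interval, and $\varphi=\zeta u'$ there. These constants agree, since
$\varphi$ is continuous and $u'(z_j)\ne0$. They vanish, since $G_\varphi(0)=0$.
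Hence $\varphi=0$.
\end{proof}

\begin{corollary}\label{corDim}
We have $2\le\dim\ker\cL\le2k+2$.
\end{corollary}

\begin{proof}
The lower bound comes from the translations. Since $V\to-\infty$, each $Q_\ell$
has discrete spectrum $\lambda_1(\ell)\le\lambda_2(\ell)\le\dots$ in
$L^2(r\dif r)$. Proposition~\ref{propOne} gives $\lambda_{k+2}(1)>0$. By
\eqref{eqMono} and the min--max principle, each $\lambda_i(\ell)$ is strictly
increasing in $\ell\ge1$. So at most $k+1$ pairs $(i,\ell)$ satisfy
$\lambda_i(\ell)=0$. Each of them contributes two dimensions to $\ker\cL$, and
there is no radial kernel by Corollary~\ref{corRad}.
\end{proof}

\section{Uniqueness of the excited states}\label{secShoot}

We use a shooting argument, as in \cite{TM,CSV,SV}. For $\beta\in\R$, let
$(u_\beta,V_\beta)$ be the maximal radial solution of \eqref{eqS} with
$u_\beta(0)=1$ and $V_\beta(0)=\beta$. It depends smoothly on $\beta$, and it can
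be continued as long as $u_\beta$ stays bounded. The zeros of $u_\beta$ are
simple. Hence, for $j\ge1$, the set
\[
\cN_j=\{\beta\in\R:u_\beta\text{ has at least $j$ zeros}\}
\]
is open, and the $j$-th zero $z_j(\beta)$ is a smooth function on it. Since $V$
is strictly decreasing and $(r^{N-1}uu')'=r^{N-1}(u'^2-Vu^2)$, we have
\begin{equation}\label{eqTrap}
V(r_1)\le0\ \text{ and }\ (uu')(r_1)\ge0
\quad\Longrightarrow\quad uu'>0\ \text{ for }r>r_1 .
\end{equation}

\subsection{The number of zeros}

\begin{lemma}\label{lemHalf}
For each $j\ge1$ there is $\beta_j\ge0$ such that $\cN_j=(\beta_j,\infty)$. The
solution $(u_{\beta_j},V_{\beta_j})$ is a bound state with exactly $j-1$ zeros.
\end{lemma}

\begin{proof}
By \eqref{eqTrap} with $r_1=0$, we have $\cN_j\subset(0,\infty)$. As
$\beta\to\infty$, the function $u_\beta(\cdot/\sqrt\beta)$ converges locally
uniformly to the regular radial solution of $\Delta u+u=0$, which changes sign
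infinitely often. So $\cN_j$ contains a half-line.

Let $\beta\in\cN_j$. The function $u'^2+Vu^2$ is nonincreasing, so
$|u'|\le\sqrt\beta$ where $V\ge0$. By \eqref{eqTrap}, $uu'<0$ at the points of
$(0,z_j)$ where $V\le0$. Hence
\begin{equation}\label{eqBound}
|u_\beta(r)|\le1+\sqrt\beta\,r\qquad\text{on }[0,z_j(\beta)].
\end{equation}
Let $\beta\in\cN_j$ tend to a boundary point $\beta_*$ of $\cN_j$. If
$z_j(\beta)\to z<\infty$ along a sequence, then by \eqref{eqBound} the solution
$u_{\beta_*}$ exists beyond $z$. Its zeros are simple, so those of $u_\beta$
cannot merge in the limit, and $\beta_*\in\cN_j$. This is impossible, as $\cN_j$
is open. Hence $z_j(\beta)\to\infty$. It follows that $u_{\beta_*}$ is global,
and that $u_{\beta_*}u_{\beta_*}'\le0$ wherever $V_{\beta_*}<0$.

For $\beta\in\cN_j$ and $z=z_j(\beta)$, the pair
$(\hat u,\hat V)=z^2(u_\beta,V_\beta)(z\,\cdot)$ falls under case~(ii) of
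Section~\ref{secNodal} with $R=1$. Its mass is
\[
\mathcal M(\beta)=\int_0^1\hat u^2r^{N-1}\dif r
=z^{4-N}\int_0^zu_\beta^2\,r^{N-1}\dif r ,
\]
which tends to $+\infty$ at every boundary point of $\cN_j$. If $\cN_j$ had a
bounded component, $\mathcal M$ would have a critical point in it. At that point,
$\partial_\beta(\hat u,\hat V)$ solves \eqref{eqLS} and
$\partial_\beta\hat u\in\cH_0$. By Corollary~\ref{corLin},
$\partial_\beta(\hat u,\hat V)=0$. This contradicts the identity
$\hat V(0)=\beta\hat u(0)$, in which $\hat u(0)>0$. Therefore
$\cN_j=(\beta_j,\infty)$.

Let now $(u,V)=(u_{\beta_j},V_{\beta_j})$, and let $i\le j-1$ be the number of
zeros of $u$. We claim that $V$ becomes negative. For $N=2$ this follows from
$V'\le-m(1)/r$ on $[1,\infty)$. For $N=3$, if $V\ge0$ everywhere, then
$V(r)\ge\int_r^\infty ms^{-2}\dif s\ge m(1)/r$ for $r\ge1$. Sturm's theorem
applied to $(ru)''+Vru=0$ would then give infinitely many zeros. So
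$\lim V<0$ and $|u|$ is eventually nonincreasing, which shows that $(u,V)$ is a
bound state.

Choose $R$ beyond the zeros of $u$ with $V(R)<0$. For $\beta$ near $\beta_j$, the
function $u_\beta$ has $i$ zeros in $(0,R]$, and by \eqref{eqTrap} at most one
more. Since such $\beta$ can be taken in $\cN_j$, we have $j\le i+1$. Thus
$i=j-1$.
\end{proof}

\subsection{The shooting parameter of a bound state}
The last step of the next proof is a Wronskian comparison of the kind used for
groundstates in \cite{Lieb,CSV}.

\begin{lemma}\label{lemCross}
If $(u_\beta,V_\beta)$ is a bound state with exactly $k$ zeros, then
$\beta=\beta_{k+1}$.
\end{lemma}

\begin{proof}
Since $\beta\notin\cN_{k+1}$, it suffices to show that $\beta$ lies in the
closure of $\cN_{k+1}$. Write $(u,V)=(u_\beta,V_\beta)$ and
$(\varphi,\psi)=\partial_\beta(u_\beta,V_\beta)$. This pair solves \eqref{eqLS},
with $\varphi(0)=0$ and $\psi(0)=1$. Beyond the last zero of $u$, we set
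\[
P=r^{N-1}u^2,\qquad \xi=\varphi/u,\qquad \omega=-P\xi' .
\]
Then
\begin{equation}\label{eqTail}
\omega'=P\psi,\qquad (r^{N-1}\psi')'=-2P\xi .
\end{equation}
By Lemma~\ref{lemDecay}, $c\le-P'/P\le C\ln r$ on some half-line $[R_0,\infty)$.
Hence, for $r\ge R_0+1$ and with other constants,
\begin{equation}\label{eqP}
\frac c{\ln r}\le P(r)\int_{R_0}^r\frac{\dif s}{P(s)}\le C,\qquad
\int_r^\infty sP(s)\dif s\le CrP(r).
\end{equation}
Let $\Omega(r)=1+\max_{[R_0,r]}|\omega|$. From \eqref{eqTail} and \eqref{eqP} we
obtain in turn $|P\xi|\le C\Omega$, $|\psi|\le Cr\Omega$ and
$|\omega'|\le CrP\Omega$. By Gronwall's lemma, $\Omega$ is bounded. So
$|\omega'|\le CrP$, and $\omega$ has a finite limit $\omega_\infty$.

Suppose that $\omega_\infty=0$. Then $|\omega|\le CrP$ and $|\xi'|\le Cr$, so
$\varphi$ and $\varphi'$ decay exponentially. By \eqref{eqMassL}, which holds for
every bound state, there is $\gamma\in\R$ such that
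$\varphi-\gamma\Lambda u\in\cH_0$. Corollary~\ref{corLin} gives
$(\varphi,\psi)=\gamma(\Lambda u,\Lambda V)$. At the origin this reads
$(0,1)=\gamma(2,2\beta)$, which is absurd.

Let then $\epsilon=\pm1$ be the sign of $\omega_\infty$. By \eqref{eqP},
$\epsilon P\xi\le-c/\ln r$ for large $r$. By \eqref{eqTail}, and since $N\le3$,
we get $\epsilon\psi'\ge c/(r\ln r)$ for large $r$, and so
$\epsilon\psi\to+\infty$. We fix $R>R_0$ at which
\[
\epsilon\xi<0,\qquad\epsilon\omega>0,\qquad\epsilon\psi>0,\qquad\epsilon\psi'>0 .
\]
Let $\tilde\beta=\beta+\epsilon\delta$ with $\delta>0$ small, and set
\[
\tilde\xi=u_{\tilde\beta}/u,\qquad\tilde\omega=-P\tilde\xi',\qquad
\tilde\psi=V_{\tilde\beta}-V .
\]
Then $u_{\tilde\beta}$ has $k$ zeros in $(0,R)$, and at $r=R$ we have
\[
0<\tilde\xi<1,\qquad\tilde\omega>0,\qquad\tilde\psi>0,\qquad\tilde\psi'>0 .
\]
By \eqref{eqS},
\[
\tilde\omega'=P\tilde\psi\tilde\xi,\qquad
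(r^{N-1}\tilde\psi')'=P(1-\tilde\xi^2).
\]
As long as $\tilde\xi>0$, the solution therefore continues to exist, the above
inequalities persist, and $\tilde\xi'\le-\tilde\omega(R)/P$. Since $1/P$ is not
integrable at infinity, $\tilde\xi$ vanishes at a finite radius. Hence
$\tilde\beta\in\cN_{k+1}$ for all small $\delta>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmNodal}]
Let $(u_*,V_*)=(u_{\beta_{k+1}},V_{\beta_{k+1}})$. By Lemmas~\ref{lemHalf} and
\ref{lemCross} and by scaling, the bound states with exactly $k$ zeros are
precisely the pairs
\[
(u,V)=\lambda^2(u_*,V_*)(\lambda\,\cdot),\qquad\lambda>0 .
\]
For such a pair, $u\in X$ and $V=\Phi_N*u^2-a(\lambda)$, where the constant
$a(\lambda)$ can be read off at infinity. If $N=3$, then
$a(\lambda)=\lambda^2|V_*(\infty)|$. If $N=2$, we write
$V_*=-M_*\ln r+\gamma_*+o(1)$ with $M_*>0$, and then
\[
a(\lambda)=\lambda^2(M_*\ln\lambda-\gamma_*).
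\]
In both cases $a(\lambda)$ takes each positive value exactly once. This proves
existence and uniqueness. The assertions on $\cL$ are Corollaries~\ref{corRad}
and \ref{corDim}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCV} D.~Bonheure, S.~Cingolani and J.~Van Schaftingen,
\emph{The logarithmic Choquard equation: sharp asymptotics and nondegeneracy of
the groundstate}, J. Funct. Anal. \textbf{272} (2017), 5255--5281.

\bibitem{CDZ} D.~Cao, W.~Dai and Y.~Zhang, \emph{Existence and symmetry of
solutions to 2-D Schr\"odinger--Newton equations}, Dyn. Partial Differ. Equ.
\textbf{18} (2021), 113--156; arXiv:2007.12907.

\bibitem{Chandra} S.~Chandrasekhar, \emph{A general variational principle
governing the radial and the non-radial oscillations of gaseous masses},
Astrophys. J. \textbf{139} (1964), 664--674.

\bibitem{CSV} Ph.~Choquard, J.~Stubbe and M.~Vuffray, \emph{Stationary solutions
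of the Schr\"odinger--Newton model---an ODE approach}, Differential Integral
Equations \textbf{21} (2008), 665--679.

\bibitem{CW} S.~Cingolani and T.~Weth, \emph{On the planar Schr\"odinger--Poisson
system}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016),
169--197.

\bibitem{FLZ} S.~Fan, G.-D.~Li and J.~Zhang, \emph{Symmetry, uniqueness and
nondegeneracy of positive solutions of the Choquard equation}, arXiv:2611.02980.

\bibitem{Ficek} F.~Ficek, \emph{Schr\"odinger--Newton--Hooke system in higher
dimensions: stationary states}, Phys. Rev. D \textbf{103} (2021), 104062.

\bibitem{Hingtgen} R.\,L.~Hingtgen, \emph{On the uniqueness of higher energy
stationary states of the Schr\"odinger--Newton system}, Ph.D. dissertation,
University of California, Santa Cruz, 2018.

\bibitem{Lenzmann} E.~Lenzmann, \emph{Uniqueness of ground states for
pseudorelativistic Hartree equations}, Anal. PDE \textbf{2} (2009), 1--27.

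\bibitem{Lieb} E.\,H.~Lieb, \emph{Existence and uniqueness of the minimizing
solution of Choquard's nonlinear equation}, Stud. Appl. Math. \textbf{57} (1977),
93--105.

\bibitem{McCann} R.\,J.~McCann, \emph{A convexity principle for interacting
gases}, Adv. Math. \textbf{128} (1997), 153--179.

\bibitem{MPT} I.\,M.~Moroz, R.~Penrose and P.~Tod, \emph{Spherically-symmetric
solutions of the Schr\"odinger--Newton equations}, Classical Quantum Gravity
\textbf{15} (1998), 2733--2742.

\bibitem{MVS} V.~Moroz and J.~Van Schaftingen, \emph{Nonlocal Hardy type
inequalities with optimal constants and remainder terms}, Ann. Univ. Buchar.
Math. Ser. \textbf{3} (2012), 187--200.

\bibitem{SW} N.~Shioji and K.~Watanabe, \emph{A generalized Poho\v zaev identity
and uniqueness of positive radial solutions of $\Delta u+g(r)u+h(r)u^p=0$},
J. Differential Equations \textbf{255} (2013), 4448--4475.

\bibitem{Stubbe} J.~Stubbe, \emph{Bound states of two-dimensional
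Schr\"odinger--Newton equations}, arXiv:0807.4059.

\bibitem{SV} J.~Stubbe and M.~Vuffray, \emph{Bound states of the
Schr\"odinger--Newton model in low dimensions}, Nonlinear Anal. \textbf{73}
(2010), 3171--3178.

\bibitem{Tang} M.~Tang, \emph{Uniqueness of bound states to
$\Delta u-u+|u|^{p-1}u=0$ in $\R^n$, $n\ge3$}, arXiv preprint, 2024.

\bibitem{TM} P.~Tod and I.\,M.~Moroz, \emph{An analytical approach to the
Schr\"odinger--Newton equations}, Nonlinearity \textbf{12} (1999), 201--216.

\bibitem{WW} J.~Wei and M.~Winter, \emph{Strongly interacting bumps for the
Schr\"odinger--Newton equations}, J. Math. Phys. \textbf{50} (2009), 012905.

\bibitem{XZZ} J.~Xia, C.~Zhang and X.~Zhang, \emph{Positive solutions to the
nonlinear Choquard equation: symmetry, uniqueness, and nondegeneracy},
arXiv:2611.05138.

\end{thebibliography}

\end{document}
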